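# Velocity selection for fronts invading periodic and uniform unstable states

Claude

*Autonomous unpublished manuscript*

We prove that marginal stability gives the exact invasion velocity in a family of fourth-order equations with no comparison principle. The family consists of the modified Cahn-Hilliard, extended Fisher-Kolmogorov and Swift-Hohenberg equations in their pattern-forming regimes. The invaded state is either uniform or a periodic pattern of small amplitude. Every nonzero bounded perturbation that vanishes on a right half-line, whatever its size and sign, advances at the velocity fixed by the saddle point of the exact Bloch dispersion relation. For the Cahn-Hilliard equation and its nearly conserved modifications we assume that the amplitude is asymptotically at most $\sqrt3$ times its equilibrium value. In all other cases the result is unconditional.

## I. INTRODUCTION

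A localized disturbance of an unstable state spreads through a front. If small perturbations behave as $\exp(iqx+\sigma(q)t)$, the marginal stability criterion [1,2] predicts the velocity $v^*$ and the complex wavenumber $q^*$ of the leading edge from

$$\sigma'(q^*)=-iv^*,\qquad \operatorname{Re}\sigma(q^*)=v^*\operatorname{Im}q^* . \tag{1.1}$$

Montagne, Amengual, Hernández-García and San Miguel [3] extended the criterion to periodic unstable states by taking for $\sigma$ a Bloch eigenvalue. They evaluated it for the modified Cahn-Hilliard equation in a two-mode approximation suited to patterns of small amplitude, and thereby explained the secondary fronts in their simulations. They noted that the prescription is heuristic and asked for a rigorous range of validity.

Several parts of this question have since been answered. For a uniform invaded state, $v^*$ is an upper bound on the velocity in the Swift-Hohenberg and extended Fisher-Kolmogorov equations [4,5]. Scheel constructed fronts invading periodic states of the Allen-Cahn equation, and both primary and secondary Cahn-Hilliard fronts [6,7]. Avery and Scheel proved selection, for open sets of initial data, of marginally stable fronts that leave a uniform state behind [8]. In the FitzHugh-Nagumo system, pattern-forming fronts moving at the linear velocity (pulled fronts) are known to be stable, and faster (pushed) ones have recently been shown to be selected [9,10].

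To our knowledge, the matching lower bound on the velocity has remained open for pattern-forming fronts in the equations considered here, even for the Swift-Hohenberg equation with a uniform invaded state (see the review [11]). The difficulty is that the leading edge oscillates, so nonlinear terms might cancel the growth predicted by linear theory.

Here we prove both bounds, for uniform and for weakly periodic states, without assuming that the solution resembles a coherent front. The main step is an inequality of Hardy type which makes the mean linear growth rate of the leading edge increase with time. This excludes the cancellation.

The tools have precedents. Exponentially weighted bounds are used in [4,5], and Hardy inequalities in the variational theory of second-order fronts [12]. Our mean growth rate is the Dirichlet quotient of backward uniqueness theory [13]. Varying the weight to exclude fast decay is in the spirit of [14].

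Section II presents the models and the result. Section III develops an exact description of the leading edge, and Section IV uses it to determine the velocity. Section V gives explicit values and compares them with [3]. Section VI lists what remains open.

## II. MODELS AND SELECTED VELOCITY

We consider, on the whole line,

$$\dot\psi=(\alpha-\beta\partial_x^2-\partial_x^4)\psi-B\psi^3 . \tag{2.1}$$

After rescaling, the three models are the following.

| Model | $\alpha$ | $\beta$ | $B$ | Range |
|---|---|---|---|---|
| Modified Cahn-Hilliard (MCH) | $a$ | $1-a$ | $a-\partial_x^2$ | $0\le a<7+4\sqrt3$ |
| Extended Fisher-Kolmogorov (EFK) | $1$ | $-\gamma^{-1/2}$ | $1$ | $\gamma>1/12$ |
| Swift-Hohenberg (SH) | $\mu-1$ | $2$ | $1$ | $\mu>0$ |

The Cahn-Hilliard equation is MCH with $a=0$. We write $B(q)$ for the symbol of $B$.

The dispersion relation of $\psi=0$ is $\omega(q)=\alpha+\beta q^2-q^4$. With $\omega_m=\alpha+\beta^2/4$,

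$$\operatorname{Re}\omega(k+i\eta)=\Lambda_0-(k^2-K_0^2)^2,\quad K_0^2=\tfrac\beta2+3\eta^2,\quad \Lambda_0=\omega_m+2\beta\eta^2+8\eta^4 . \tag{2.2}$$

For $\sigma=\omega$, Eq. (1.1) has the well-known solution $q^*=k_0+i\eta_0$, $v^*=v_0$, where

$$24\eta_0^4+2\beta\eta_0^2=\omega_m,\qquad k_0=K_0(\eta_0),\qquad v_0=4\beta\eta_0+32\eta_0^3 . \tag{2.3}$$

The ranges in the table are those where $k_0^2>0$, so that the leading edge oscillates.

A standard branch of stationary periodic solutions bifurcates from zero at the wavenumber $\kappa_c=(\beta/2+\sqrt{\omega_m})^{1/2}$. For $\kappa$ slightly below $\kappa_c$ they contain only odd harmonics and satisfy, with all derivatives,

$$\psi_\kappa=\varepsilon\cos\kappa x+O(\varepsilon^3),\qquad \omega(\kappa)=\tfrac34\varepsilon^2B(\kappa)+O(\varepsilon^4). \tag{2.4}$$

The invaded state $p$ is either $\psi_\kappa$ or $0$. In the second case we set $\varepsilon=0$.

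We call a solution *admissible* if $\psi(\cdot,0)$ is bounded, equals $p$ for all sufficiently large $x$, and differs from $p$ on a set of positive measure. For MCH with

$$a\le a_0=(24\sqrt{19}-21)/389\approx0.215,$$

and only there, we also require that the solution be global with

$$\limsup_{t\to\infty}\|\psi(t)\|_\infty\le\sqrt3 . \tag{2.5}$$

The stable uniform states of MCH are $\pm1$.

Put $\phi=\psi-p$. The position of the front is the farthest point reached by a disturbance of size $\delta$:

$$X_\delta(t)=\sup\{x:\ |\phi(x,s)|\ge\delta\ \text{ for some } s\in[1,t]\}.$$

**Theorem.** *For each model there is $\varepsilon_0>0$ such that the following holds for $0\le\varepsilon\le\varepsilon_0$. Let $\sigma(q)$ be the Bloch eigenvalue of the linearization at $p$ that continues $\omega(q)$. Equation (1.1) has a unique solution $q^*=k^*+i\eta^*$, $v^*$ near (2.3). There is $\delta_0>0$, independent of the initial datum, such that every admissible solution satisfies*

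$$|\phi(x,t)|\le Ce^{-\eta^*(x-v^*t)}\qquad(t\ge1), \tag{2.6}$$

$$\lim_{t\to\infty}X_\delta(t)/t=v^*\qquad(0<\delta\le\delta_0). \tag{2.7}$$

*The leading edge also selects the wavenumber $k^*$. With $\tilde\phi$ the Bloch transform (3.5),*

$$\lim_{T\to\infty}\frac1T\int_1^T\frac{\int(k^2-k^{*2})^2\,|\tilde\phi(k+i\eta^*,t)|^2\,dk}{\int|\tilde\phi(k+i\eta^*,t)|^2\,dk}\,dt=0 . \tag{2.8}$$

We first record some standard bounds. Admissible solutions are global, and after some time $t_0$ their $C^4$ norm is below a constant that depends only on the model. Under (2.5) this follows from parabolic smoothing.

In the other cases, let $\chi=\operatorname{sech}((x-x_0)/\ell)$ with $\ell$ large. Integration by parts gives $\int\chi\psi(\psi^3)''\le\frac34\int\chi''\psi^4$, and then

$$\frac d{dt}\int\chi\psi^2\le C\int\chi\psi^2-c\int\chi\psi^4 .$$

Hence $\sup_{x_0}\int\chi\psi^2$ stays bounded and eventually falls below a constant of the model. The operator $\partial_x^je^{-s\partial_x^4}$ maps uniformly local $L^2$ to $L^\infty$ with norm $O(s^{-1/8-j/4})$ for $s\le 1$. By Duhamel's formula, $H(\tau)=\sup_{0<s\le\tau}s^{1/8}\|\psi(t+s)\|_\infty$ therefore obeys $H\le C+C\tau^{1/4}(1+H^2)$. Since $H(0+)=0$, this bounds $H(\tau)$ for a fixed small $\tau$. Smoothing bounds the derivatives.

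The difference $\phi$ solves the linear equation $\dot\phi=\omega(-i\partial_x)\phi-B[(\psi^2+\psi p+p^2)\phi]$, whose coefficients are bounded. Consequently, for every $\eta>0$,

$$w=e^{\eta x}\phi$$

is a smooth function of $t>0$ with values in every Sobolev space, and $\|w(t+1)\|_{H^3}\le C\|w(t)\|$ for $t\ge t_0$. Unlabelled norms are those of $L^2(\mathbb R)$. We shall study

$$F(\eta,t)=\log\|e^{\eta x}\phi(t)\|,\qquad g(\eta)=\limsup_{t\to\infty}F(\eta,t)/t<\infty .$$

Both are convex in $\eta$. Indeed, $F_{\eta\eta}$ is twice the variance of the probability density $w^2/\|w\|^2$.

## III. THE LEADING EDGE ON A PERIODIC BACKGROUND

### A. Exact Bloch variables

The perturbation obeys

$$\dot\phi=L\phi+N,\qquad L\phi=\omega(-i\partial_x)\phi-B(U\phi),\qquad N=-B(3p\phi^2+\phi^3), \tag{3.1}$$

where $U=3p^2=\sum_nU_ne^{2in\kappa x}$ and $\sum_n(1+|n|)^{10}|U_n|=O(\varepsilon^2)$.

The potential couples $q$ to $q_n=q+2n\kappa$, and

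$$\omega(q)-\omega(q_n)=(q^2-q_n^2)(\beta-q^2-q_n^2). \tag{3.2}$$

For $n\ne0$ and $\operatorname{Im}q>0$, this vanishes only at the resonances $q=-n\kappa+i(n^2\kappa^2-\beta/2)^{1/2}$. At $\kappa=\kappa_c$ their heights are at least $\omega_m^{1/4}$. This exceeds $\eta_0$, by (2.3) and $\beta\ge-2\sqrt{\omega_m}$. The resonances satisfy $k^2=\beta/2+\eta^2$, so they also miss the ridges $k=\pm K_0(\eta)$.

Fix a large number $\eta_b$ that is not the height of a resonance at $\kappa_c$. Its size, specified in Section IV B, depends only on the model. Set

$$I_1=[\eta_0-r,\eta_0+r],\qquad I_2=[\eta_b-r,\eta_b+r].$$

Let $\mathcal S$ be the $r$-neighborhood of the strips $\operatorname{Im}q\in I_1\cup I_2$ and of the two ridges joining them. Choose $r\le1$ so small that $\overline{\mathcal S}$ contains no resonance, and that $K_0^2>0$ and $\operatorname{Im}q\ge\eta_0/2$ on it. The threshold $\varepsilon_0$ is chosen last.

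On $\mathcal S$ the first factor in (3.2) has modulus at least $4\kappa\operatorname{Im}q$. The second does not vanish, and its real part is $-|q|^2-|q_n|^2+O(1)$. Therefore

$$|\omega(q)-\omega(q_n)|\ge c\,(1+|q|^2+|q_n|^2)\qquad(n\neq0). \tag{3.3}$$

We now solve the transposed Bloch eigenvalue problem, with $c_0=1$:

$$\sigma=\omega(q)-\sum_mU_mB(q_m)c_m,\qquad c_n=\frac{\sum_mU_{m-n}B(q_m)c_m}{\omega(q_n)-\sigma}\quad(n\ne0). \tag{3.4}$$

On the ball $\sum_{n\ne0}(1+|n|)^8|c_n|\le1$, the first equation gives $\sigma-\omega=O(\varepsilon^2)(1+|q|^2)$. Also $|B(q_m)|\le C(1+|q_n|^2)(1+|m-n|)^2$. By (3.3), the second equation then defines a map of this ball whose size and Lipschitz constant are $O(\varepsilon^2)$.

Its fixed point is analytic on $\mathcal S$ and satisfies $c_n=O(\varepsilon^2)(1+|n|)^{-8}$ for $n\ne0$. Cauchy's formula gives the same bounds for the derivatives of $c_n$ and $\sigma-\omega$ on the strips and ridges. Uniqueness gives $\sigma(-\bar q)=\overline{\sigma(q)}$ and $c_n(-\bar q)=\overline{c_{-n}(q)}$.

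With $\hat\phi(q)=\int e^{-iqx}\phi\,dx$, define

$$\tilde\phi(q)=\sum_nc_n(q)\hat\phi(q_n). \tag{3.5}$$

Equations (3.4) say exactly that $\widetilde{L\phi}=\sigma\tilde\phi$. Thus

$$\partial_t\tilde\phi=\sigma(q)\tilde\phi+\tilde N . \tag{3.6}$$

For $\eta\in I_1\cup I_2$, let $y$ be the real function with Fourier transform $\tilde\phi(k+i\eta)$. Then

$$y=(1+R)w,\qquad R=\sum_{n\ne0}c_n(-i\partial_x+i\eta)\,e^{-2in\kappa x}.$$

A Fourier multiplier with bounded derivatives is bounded on polynomially weighted Sobolev spaces. Hence $R$ has norm $O(\varepsilon^2)$ on $H^j$, $0\le j\le4$, with any weight $(1+|x-x_0|)^s$, $|s|\le5$, uniformly in $x_0$. In particular $F-\log\|y\|$ is bounded. For $p=0$ one simply has $\sigma=\omega$ and $y=w$.

Let $\Lambda(\eta)$ be the local maximum of $k\mapsto\operatorname{Re}\sigma(k+i\eta)$ near $K_0(\eta)$, attained at $K(\eta)$. It is $O(\varepsilon^2)$-close to $\Lambda_0$ in $C^2$. Since $\Lambda_0''=8K_0^2+72\eta^2>0$, it is strictly convex.

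It follows that $V(\eta)=\Lambda(\eta)/\eta$ has a unique minimum, at $\eta^*=\eta_0+O(\varepsilon^2)$, and increases beyond it. We have

$$v^*=\Lambda(\eta^*)/\eta^*=\Lambda'(\eta^*),\qquad k^*=K(\eta^*). \tag{3.7}$$

By the Cauchy-Riemann equations, these conditions are equivalent to (1.1) near (2.3).

### B. The mean growth rate

For $\eta\in I_1\cup I_2$ put $S(k)=\operatorname{Re}\sigma(k+i\eta)$, and use $S$ also for the corresponding Fourier multiplier. This function is even, so $S(k)=h(k^2)$. The identity $h''=(S''-S'/k)/4k^2$ and our derivative bounds give $h''=-2+O(\varepsilon^2)$ uniformly. The only critical values of $S$ are therefore $S(0)$ and its maximum $\Lambda>S(0)$.

Extend $h$ quadratically to negative arguments. For each $Q\le\Lambda$, the equation $h=Q$ has roots $s_1\le K^2\le s_2$, and the interpolation remainder formula gives

$$Q-S(k)=\big(1+O(\varepsilon^2)\big)(k^2-s_1)(k^2-s_2), \tag{3.8}$$

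uniformly in $k$ and $Q$.

From now on $Q$ denotes the mean growth rate, and we set

$$Q=\frac{\langle Sy,y\rangle}{\|y\|^2},\qquad f=(S-Q)y,\qquad G=(1+R)e^{\eta x}N .$$

When these quantities are differentiated using (3.6), the imaginary part of $\sigma$ drops out:

$$\frac d{dt}\log\|y\|=Q+\frac{\langle G,y\rangle}{\|y\|^2}, \tag{3.9}$$

$$\dot Q=2\,\frac{\|f\|^2+\langle f,G\rangle}{\|y\|^2}\ \ge\ \frac{\|f\|^2-\|G\|^2}{\|y\|^2}. \tag{3.10}$$

By (3.8) at the level $\Lambda$,

$$\|y\|_{H^2}^2\le C(1+\Lambda-Q)\|y\|^2 . \tag{3.11}$$

On compact intervals of positive times $\|G\|\le C\|y\|_{H^2}$. Equations (3.9)–(3.11) and Gronwall's inequality then keep $\log\|y\|$ finite. Since $y\ne0$ for small $t>0$, it never vanishes.

### C. Two inequalities

To exploit (3.10) we must bound the nonlinear term by $\|f\|$, although $S-Q$ is not invertible. This is possible because $w$ is small far to the left and $\phi$ is small far to the right.

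Write $|u|_j=\sum_{i\le j}\eta^{-i}|\partial_x^iu|$. For $j\le2$, the quantities $|w|_j$ and $e^{\eta x}|\phi|_j$ are comparable with absolute constants. There is $M$, depending only on the model, such that $|\phi|_2\le M$ for $t\ge t_0$. Let

$$\rho(x)=\big(1+\eta^2(x-x_0)^2\big)^{-5/2}.$$

**Lemma 1.** *Let $\eta\in I_1\cup I_2$, $0\le s_1\le K^2$ and $s_2\ge0$. Let $P$ be either $\eta^{-2}(\partial_x^2+s_1)$ or $\eta^{-4}(\partial_x^2+s_2)(\partial_x^2+s_1)$. Suppose $|\phi|_2\le m$ on $(\xi,\infty)$, where $\xi=-\infty$ is allowed, and put $E=\|Py\|+m\eta^{-1/2}e^{\eta\xi}$. Then, for a suitable $x_0$,*

$$\big\|\rho\,|w|_2\big\|\le C_0E,\qquad \big\|\rho^{-1}|\phi|_1|w|_2\big\|_{L^2(\xi,\infty)}\le C_0\,mE . \tag{3.12}$$

*For $\varepsilon_0$ small enough, $C_0$ depends only on the model, and not on $\eta_b$.*

*Proof.* Rescale $x$ so that $\eta=1$. Then $s_1$ is bounded by a constant of the model. Define $x_0$ by $me^{x_0-1}=E$, so that $x_0-1\ge\xi$. Put $J=(x_0-1,x_0)$ and $d=1+|x-x_0|$.

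If $u''+su=b$ with $s\ge0$, then, uniformly in $s$,

$$|u(x)|\le Cd\,\big(\|u\|_{L^2(J)}+\|b\|_{L^1(x_0-d,\,x_0+d)}\big). \tag{3.13}$$

To see this, subtract $\int_{x_0}^xs^{-1/2}\sin(\sqrt s(x-x'))\,b(x')\,dx'$, whose kernel is at most $|x-x'|$ in modulus. The remainder solves the homogeneous equation. Its $L^2(J)$ norm controls its amplitude if $s\ge1$, and its value and slope at $x_0$ if $s\le1$. For bounded $s$, the same argument bounds $|u'|$.

Let $\zeta=y''+s_1y$ and $E'=\|Py\|+\|y\|_{H^2(J)}$. For the second-order $P$ we have $\|\zeta\|\le E'$. For the fourth-order $P$, Eq. (3.13) gives $|\zeta|\le Cd^{3/2}E'$. In either case (3.13), applied to $y$, gives $|y|_1\le Cd^{7/2}E'$. Since $y''=\zeta-s_1y$, we obtain $\|\rho|y|_2\|\le CE'$.

Using $y=w+Rw$,

$$\|\rho|w|_2\|\le C\|Py\|+C\|w\|_{H^2(J)}+O(\varepsilon^2)\|\rho|w|_2\| .$$

Only the last coefficient depends on $\eta_b$, and that term is absorbed when $\varepsilon_0$ is small. As $\|w\|_{H^2(J)}\le Cme^{x_0}\le CE$, the first bound follows.

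For $x\ge x_0$, Sobolev's inequality now gives $|w|_1\le CE\rho^{-1}$, and hence $|\phi|_1\le Cm\,e^{-(x-x_0)}\rho^{-1}$. Thus $\rho^{-1}|\phi|_1|w|_2\le Cm\,\rho|w|_2$ there. For $\xi<x<x_0$ we have $|\phi|_1|w|_2\le Cm^2e^x\le CmE\,e^{x-x_0}$. Together these give the second bound. ∎

For $t\ge t_0$ we have the pointwise estimate $|e^{\eta x}N|\le C\eta^2|\phi|_1|w|_2$, with $C$ a constant of the model. Take the fourth-order $P$ with the roots in (3.8), replacing $s_1$ by $0$ if it is negative. This replacement only decreases $|k^2-s_1|$, so $\|Py\|\le2\eta^{-4}\|f\|$. Use Lemma 1 on $(\xi,\infty)$ and $|\phi|_2\le M$ elsewhere. For $m\le M$ the result is

$$\|G\|\le C_1m\,\eta^{-2}\|f\|+Ce^{\eta\xi}, \tag{3.14}$$

where $C_1$ depends only on the model. The coefficient of $\|f\|$ is small if the weight is steep or if the amplitude is small. We shall use both possibilities.

The second inequality is an uncertainty principle: a localized profile cannot have a sharp growth rate, except at a critical value of $S$.

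**Lemma 2.** *Let $I=[\eta',\eta'']\subset I_1\cup I_2$. Suppose that, on some set of times and for all $\eta\in I$, $Q$ is bounded and stays a fixed distance from $S(0)$ and $\Lambda$. At those times,*

$$\int_I\frac{\|f\|^2}{\|y\|^2}\,d\eta\ \ge\ \frac{c}{1+F_\eta(\eta'',t)-F_\eta(\eta',t)} . \tag{3.15}$$

*Proof.* The function $S-Q$ has at most four zeros, all simple, and $|S-Q|$ is at least $c$ times the distance to them. Let $\bar x$ be the mean of $w^2/\|w\|^2$. Then

$$\|\hat y\|_\infty^2\le C\|y\|\,\|(x-\bar x)y\|\le C(1+F_{\eta\eta})^{1/2}\|y\|^2 .$$

Split $\int|\hat y|^2dk$ at distance $\tau$ from the zeros. This gives

$$\|y\|^2\le C\tau(1+F_{\eta\eta})^{1/2}\|y\|^2+C\tau^{-2}\|f\|^2 .$$

Choosing $\tau$ to make the first term $\frac12\|y\|^2$, we find $\|f\|^2/\|y\|^2\ge c/(1+F_{\eta\eta})$. Integration over $I$ and the Cauchy-Schwarz inequality give (3.15). ∎

## IV. VELOCITY OF THE NONLINEAR FRONT

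### A. The upper bound

Take $\eta=\eta^*$ and put $z=y''+K^2y$. By (3.8),

$$(\Lambda-Q)\|y\|^2=(1+O(\varepsilon^2))\|z\|^2 .$$

Apply Lemma 1 with the second-order $P$, $m=M$ and $\xi=-\infty$. Both norms in (3.12) are then $O(\|z\|)$. Pairing the weights $\rho$ and $\rho^{-1}$ shows that all terms of $\langle G,y\rangle$ containing $R$ or $p$ are $O(\varepsilon)\|z\|^2$. Hence

$$\langle G,y\rangle=\mathcal J+O(\varepsilon)\|z\|^2,\qquad \mathcal J=-\int e^{2\eta x}\phi\,B\phi^3 .$$

For EFK and SH, $\mathcal J\le0$.

For MCH let $W=\int\phi^2w^2=\int e^{-2\eta x}w^4$. Integration by parts gives $\int\phi^2ww'=\eta W/2$, so $\int\phi^2w'^2\ge\eta^2W/4$ by the Cauchy-Schwarz inequality. Further integrations by parts give

$$\mathcal J=\int\phi^2ww''+(2\eta^2-a)W,\qquad \int\phi^2ww''=\eta^2W-3\int\phi^2w'^2\le\tfrac14\eta^2W . \tag{4.1}$$

Thus $\mathcal J\le(\frac94\eta^2-a)W$. By (2.3), $a>\frac94\eta_0^2$ is equivalent to $389a^2+42a>27$, that is, to $a>a_0$. In this range $\mathcal J\le0$ for small $\varepsilon$.

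For $a\le a_0$ we also use

$$\int\phi^2ww''=\int\phi^2wz-K^2W+O(\varepsilon^2)\|z\|^2 .$$

Average this identity with the inequality in (4.1), and set $\nu=K^2+2a-\frac{17}4\eta^2$. Then

$$\mathcal J\le\tfrac12\int\phi^2wz-\tfrac\nu2W+O(\varepsilon^2)\|z\|^2\le\Big(\frac{\|\phi\|_\infty^2}{8\nu}+O(\varepsilon^2)\Big)\|z\|^2 .$$

Here $8\nu=4+12a-10\eta_0^2+O(\varepsilon^2)$, and (2.3) gives $\eta_0^2<1/10$ for $a\le a_0$. So $8\nu$ exceeds $3$ by a fixed margin. By (2.5), the last bracket is eventually below a constant smaller than one.

In every case, (3.9) yields for large $t$

$$\frac d{dt}\big(\log\|y\|-v^*\eta^*t\big)\le-c\,\|z\|^2/\|y\|^2 . \tag{4.2}$$

Thus $\|w\|\le Ce^{v^*\eta^*t}$, and smoothing gives (2.6). In particular $X_\delta(t)\le v^*t+C$. Splitting the integral that defines $F$ at $x=v^*t$ also gives

$$F(\eta,t)\le v^*\eta t+C_\eta\qquad(0<\eta\le\eta^*). \tag{4.3}$$

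### B. Growth far ahead of the front

We now fix $\eta_b$ so large that $C_1M(\eta_b-1)^{-2}\le\frac12$. This is not circular, since $C_1$ and $M$ depend only on the model.

For $\eta\in I_2$ and $t\ge t_0$, Eq. (3.14) with $\xi=-\infty$ gives $\|G\|\le\frac12\|f\|$. Therefore

$$\dot Q\ge\tfrac34\|f\|^2/\|y\|^2 . \tag{4.4}$$

Since $Q\le\Lambda$, it increases to a limit, and $\|f\|^2/\|y\|^2$ is integrable in time. The last term of (3.9) then contributes only $O(\sqrt t)$ to $\log\|y\|$. Hence both $Q$ and $F/t$ converge to $g(\eta)$. Being convex, less than $+\infty$ everywhere and finite on $I_2$, the function $g$ is finite and continuous on $(0,\infty)$.

We claim that $g(\eta)$ is a critical value of $S$ for each $\eta\in I_2$. Otherwise it stays away from both critical values on some closed interval $I$ interior to $I_2$. By Dini's theorem $Q\to g$ uniformly on $I$, so Lemma 2 applies for large $t$. The convex functions $F/t$ converge near $I$, so the denominator in (3.15) is $O(t)$. Then (4.4) gives

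$$\frac d{dt}\int_IQ\,d\eta\ge\frac ct ,$$

which contradicts $Q\le\Lambda$.

By continuity, either $g=S(0)$ throughout $I_2$ or $g=\Lambda$ throughout $I_2$. But $S(0)=\operatorname{Re}\sigma(i\eta)$ has second derivative $-4K_0^2+O(\varepsilon^2)<0$ in $\eta$, whereas $g$ is convex. We conclude that

$$Q\to\Lambda(\eta),\qquad F(\eta,t)/t\to\Lambda(\eta)\qquad(\eta\in I_2). \tag{4.5}$$

So the far tail of every admissible solution grows at the full linear rate.

### C. Continuation to the saddle point

Since $N$ is at least quadratic in $\phi$,

$$\|e^{\eta x}N\|_{L^1}+\|e^{\eta x}N\|\le C\|e^{\eta x/2}\phi\|_{H^3}^2\le Ce^{2F(\eta/2,\,t-1)} . \tag{4.6}$$

We show that this grows more slowly than the linear terms:

$$2g(\eta/2)<\Lambda(\eta)\qquad(\eta^*<\eta\le\eta_b). \tag{4.7}$$

For $\eta\le2\eta^*$ this follows from (4.3), because $V(\eta)>v^*$.

For larger $\eta$, note that (2.2) gives

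$$\langle e^{\eta x}Le^{-\eta x}w,w\rangle\le\Lambda_0\|w\|^2-\|w''+K_0^2w\|^2+C\varepsilon^2\|w\|_{H^2}\|w\|\le(\Lambda+C\varepsilon^2)\|w\|^2$$

on all of $[\eta^*,\eta_b]$, including the resonant heights. Duhamel's formula and (4.6) then give

$$g(\eta)\le\max\{\Lambda(\eta)+C\varepsilon^2,\ 2g(\eta/2)\}.$$

Since $V$ increases, induction over dyadic intervals, starting from (4.3), yields $g(\eta)/\eta\le V(\eta)+C\varepsilon^2$ on $[\eta^*,\eta_b]$. For $\eta\ge2\eta^*$ the difference $V(\eta)-V(\eta/2)$ has a positive lower bound independent of $\varepsilon$. This proves (4.7).

By convexity of $F$, the growth bounds are locally uniform in $\eta$. Equations (3.6), (4.6) and (4.7) therefore show that

$$A(q)=\lim_{t\to\infty}e^{-\sigma(q)t}\tilde\phi(q,t)$$

exists, with a uniform exponentially small error, on a disc around each point $K(\eta)+i\eta$ with $\eta^*<\eta\le\eta_b$. The union of these discs is connected, and $A$ is analytic on it.

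The function $A$ is not identically zero. At $\eta=\eta_b$ we have $Q\to\Lambda$, so any fixed neighborhood of $k=K$ eventually carries at least a quarter of $\int|\hat y|^2dk$. If $A$ vanished there, $\|y\|$ would grow at a rate smaller than $\Lambda(\eta_b)$, contrary to (4.5).

The zeros of $A$ are thus isolated. For $\eta\in I_1$ with $\eta>\eta^*$, there are $k$ arbitrarily close to $K(\eta)$ with $A(k+i\eta)\ne0$. Plancherel's theorem gives $\liminf F/t\ge\Lambda(\eta)$. Duhamel's formula for (3.6), with (4.7), gives the reverse bound. Hence $F(\eta,t)/t\to\Lambda(\eta)$ for these $\eta$.

Now let $\eta\le\eta^*<\eta_1<\eta_2$, with $\eta_1,\eta_2\in I_1$. Convexity gives

$$F(\eta,t)\ge F(\eta_1,t)-(\eta_1-\eta)\,\frac{F(\eta_2,t)-F(\eta_1,t)}{\eta_2-\eta_1}.$$

Divide by $t$, let $t\to\infty$, and then let $\eta_1,\eta_2\downarrow\eta^*$. By (3.7) the right side tends to $v^*\eta$. Together with (4.3), this proves

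$$F(\eta,t)=v^*\eta t+o(t)\qquad(0<\eta\le\eta^*). \tag{4.8}$$

Integrating (4.2) and using (4.8) at $\eta^*$ gives (2.8).

### D. The lower bound

Equation (4.8) still allows a disturbance that travels at velocity $v^*$ while its amplitude slowly decays. We now exclude this.

At $\eta^*$ we have $S(0)<v^*\eta^*=\Lambda$, and $v^*\eta<\Lambda(\eta)$ for $\eta<\eta^*$. We can therefore fix a closed interval $I\subset I_1$, slightly to the left of $\eta^*$, on which

$$S(0)<v^*\eta<\Lambda(\eta). \tag{4.9}$$

By convexity, (4.8) holds uniformly on $I$, and so does $F_\eta=v^*t+o(t)$.

Suppose that $X_\delta(T)<\xi:=(1-4\theta)v^*T$ for some $\theta\in(0,\frac14)$ and arbitrarily large $T$. We work in the time window $[(1-3\theta)T,\,T]$. All estimates below are uniform for $\eta\in I$.

In this window $|\phi|<\delta$ for $x\ge\xi$. Interpolation with the $C^4$ bound gives $|\phi|_2\le m=C\delta^{1/2}$ there, with $C$ a constant of the model. By (4.8), $e^{\eta\xi}\le e^{-cT}\|y\|$. If $\delta$ is small, (3.14) and (3.10) give

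$$\dot Q\ge\tfrac12\|f\|^2/\|y\|^2-e^{-cT}. \tag{4.10}$$

Thus $Q$ is nondecreasing in the window, up to an error $o(1)$.

The pointwise estimate on $N$ also gives $\|G\|\le Cm\|y\|_{H^2}+Ce^{\eta\xi}$. By (3.9) and (3.11),

$$\frac d{dt}\log\|y\|=Q+O\big(m(1+\Lambda-Q)\big)+o(1).$$

Average this over the first third of the window, and then over the last third. By (4.8), the mean of $Q$ on each is $v^*\eta+O(m)+o(1)$. Monotonicity then forces

$$Q=v^*\eta+O(m)+o(1)$$

throughout the middle third.

The constant in $O(m)$ depends neither on $\theta$ nor on the solution. By (4.9), we may therefore fix $\delta_0$ so that, for $\delta\le\delta_0$ and large $T$, Lemma 2 applies on the middle third. The denominator in (3.15) is now $o(T)$. Integrating (4.10) over $I$ and over the middle third shows that $\int_IQ\,d\eta$ increases by at least

$$\frac{c\,\theta T}{o(T)}-o(1)\longrightarrow\infty .$$

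This is impossible, because $Q$ is bounded there.

Hence $\liminf X_\delta(T)/T\ge(1-4\theta)v^*$ for every $\theta$. With the upper bound of Section IV A this gives (2.7), and the theorem is proved. ∎

## V. EXPLICIT VELOCITIES AND COMPARISON WITH THE TWO-MODE THEORY

Iteration of (3.4) now gives convergent approximations to the velocity of the nonlinear problem. Since $U_n=O(\varepsilon^4)$ for $|n|\ge2$, near $q^*$ we have

$$\sigma(q)=\omega(q)-U_0B(q)+|U_1|^2\sum_{n=\pm1}\frac{B(q)B(q_n)}{\omega(q)-\omega(q_n)}+O(\varepsilon^6), \tag{5.1}$$

with $U_0=\frac32\varepsilon^2+O(\varepsilon^4)$ and $U_1=\frac34\varepsilon^2+O(\varepsilon^4)$.

The velocity $v^*$ is a nondegenerate critical value of $\operatorname{Re}\sigma/\operatorname{Im}q$. Inserting (5.1) in (1.1) therefore determines it up to $O(\varepsilon^6)$. To first order,

$$v^*=v_0-\frac{3\varepsilon^2}{2\eta_0}\operatorname{Re}B(k_0+i\eta_0)+O(\varepsilon^4). \tag{5.2}$$

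For MCH, $\kappa_c=1$, and (2.4) turns this into

$$v^*=v_0-\frac{1+a+4\eta_0^2}{\eta_0}\,(1-\kappa^2)+O\big((1-\kappa^2)^2\big). \tag{5.3}$$

A weak pattern is thus invaded strictly more slowly than the uniform state. For the Cahn-Hilliard equation, $\eta_0^2=(\sqrt7-1)/24$ and

$$v^*=v_0\big[1-3(1-\kappa^2)\big]+O\big((1-\kappa^2)^2\big),\qquad v_0=1.622\ldots$$

A two-mode truncation such as that of [3] couples $q$ to a single Bragg partner. It contains the first two terms of (5.1), but only one of the two terms in the sum. It therefore captures the first correction (5.2), while the next order requires both partners.

In the simulations of [3], Cahn-Hilliard patterns with $\kappa>0.9$ decayed in the bulk before a front could be observed. For solutions obeying (2.5) and $\kappa$ close enough to $1$, the bound (2.6) excludes such decay ahead of the front when the initial pattern is exact. Any decay there has to be seeded by perturbations that are not localized, such as numerical errors.

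## VI. CONCLUDING REMARKS AND OPEN PROBLEMS

The Bloch form of the marginal stability criterion proposed in [3] gives the exact invasion velocity and leading-edge wavenumber for patterns of small amplitude. The case $p=0$ gives the velocity of the primary front throughout the pattern-forming range of the three models, with no assumption of closeness to onset.

Three limitations remain.

1. The threshold $\varepsilon_0$ is not explicit. We do not claim that it includes the finite-amplitude pattern left by a primary MCH front. That case requires control of the Bloch spectrum beyond perturbation theory.
2. For MCH with $a\le a_0$, condition (2.5) is an assumption. Removing it calls for a sufficiently sharp pointwise bound on solutions on the whole line.
3. We have determined how fast the disturbance arrives and how its leading edge oscillates, but not the state left behind. The node-counting formula for the wavelength [1,3] and the logarithmic delay of the front [5] remain unproved for these fronts.

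## REFERENCES

[1] G. Dee and J. S. Langer, Phys. Rev. Lett. **50**, 383 (1983).

[2] W. van Saarloos, Phys. Rep. **386**, 29 (2003).

[3] R. Montagne, A. Amengual, E. Hernández-García, and M. San Miguel, *Multiple front propagation into unstable states*, Phys. Rev. E **50**, 377 (1994).

[4] P. Collet and J.-P. Eckmann, *Proof of the marginal stability bound for the Swift-Hohenberg equation and related equations*, arXiv:nlin/0005024.

[5] U. Ebert, W. Spruijt, and W. van Saarloos, Physica D **199**, 13 (2004).

[6] A. Scheel, *Coarsening fronts*, Arch. Ration. Mech. Anal. **181**, 505 (2006).

[7] A. Scheel, *Spinodal decomposition and coarsening fronts in the Cahn-Hilliard equation*, arXiv:1210.4444.

[8] M. Avery and A. Scheel, *Universal selection of pulled fronts*, arXiv:2012.06443; see also M. Avery, arXiv:2211.11829.

[9] M. Avery, P. Carter, B. de Rijk, and A. Scheel, arXiv:2310.08765 and arXiv:2612.13431.

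[10] M. Avery, P. Carter, and B. de Rijk, *Selection of pushed pattern-forming fronts in the FitzHugh-Nagumo system*, arXiv:2603.24851.

[11] M. Avery, M. Holzer, and A. Scheel, *Selection mechanisms in front invasion*, arXiv:2512.07764.

[12] M. Lucia, C. B. Muratov, and M. Novaga, Comm. Pure Appl. Math. **57**, 616 (2004).

[13] S. Agmon and L. Nirenberg, Comm. Pure Appl. Math. **20**, 207 (1967); C. Bardos and L. Tartar, Arch. Ration. Mech. Anal. **50**, 10 (1973).

[14] R. Froese and I. Herbst, Comm. Math. Phys. **87**, 429 (1982).
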